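\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Prob}{\mathbf P}
\newcommand{\B}{\mathsf B}
\newcommand{\f}{\mathbf f}
\newcommand{\g}{\mathbf g}
\newcommand{\e}{\mathbf e}
\begin{document}

\title{A sharp quantitative form of Kobayashi's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^n$, $n\geq2$, be a Kostlan random hypersurface of large degree $d$. Let $\B$ be the supremum of the derivatives at the origin of holomorphic unit discs in $X$, or in $\PP^n\setminus X$. We show that $\B$ has order $(\log d)^{1/4}/\sqrt d$ with high probability. For every $b$ beyond this threshold, the probability that $\B>b$ is $(1+b^4)^{-\Theta(d^2)}$.
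\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kobayashi conjectured in 1970 \cite{Kob} that a general hypersurface $X\subset\PP^n$ of large degree is hyperbolic, and that so is its complement. This was proved by Siu \cite{Siu}, and by another method by Brotbek \cite{Bro} and Brotbek--Deng \cite{BD}. B\'erczi and Kirwan \cite{BK} obtained a polynomial degree bound in the compact case. Recently Guo, Hou and Xie used probabilistic methods to reach the optimal degrees for almost every equation, in all dimensions for complements and in large dimensions for hypersurfaces (see \cite{GHX} and the account in \cite[\S1]{GHX2}).

These theorems assert that a certain number is finite. For $Y\subset\PP^n$ put
\[
\B(Y)=\sup\big\{\|f'(0)\| : f\colon\{|z|<1\}\to Y\text{ holomorphic}\big\},
\]
with the Fubini--Study norm. Thus $1/\B(Y)$ is the infimum of the Kobayashi--Royden metric of $Y$ on unit vectors. The hypersurface $X$ is hyperbolic exactly when $\B(X)<\infty$, and its complement is hyperbolically embedded exactly when $\B(\PP^n\setminus X)<\infty$.

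The quantitative problem is to find the size of these numbers for a typical equation, and the proportion of equations for which they are large. Mohsen \cite{Moh} used Donaldson--Auroux theory to construct particular hypersurfaces of degree $d$ with $\B(X)=O(1/\sqrt d)$. Dinh, Nguyen and Vu \cite{DNV} introduced other invariants, the hyperbolic indices, and showed that they grow at least linearly in $d$ on general hypersurfaces. To our knowledge, neither the typical order of $\B$ nor the order of its tail was known. We determine both.

Fix $n\geq2$. Let $F$ be a Kostlan form of degree $d$, that is, a standard Gaussian for the unitarily invariant Hermitian product. Put $X=\{F=0\}$ and
\[
\beta_d=(\log d)^{1/4}\big/\sqrt d .
\]

\begin{theorem}\label{main}
There are constants $c,C,d_0>0$, depending only on $n$, such that for $d\geq d_0$, for $Y=X$ or $Y=\PP^n\setminus X$, and for \emph{every} $b\geq C\beta_d$,
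\[
(1+b^4)^{-Cd^2}\ \leq\ \Prob\big(\B(Y)>b\big)\ \leq\ (1+b^4)^{-cd^2}.
\]
\end{theorem}

Letting $b\to\infty$ recovers both parts of Kobayashi's conjecture for almost every equation of large degree. The threshold in Theorem~\ref{main} is also the typical value.

\begin{theorem}\label{typical}
With the same conventions, $c\beta_d\leq\B(Y)\leq C\beta_d$ with probability at least $1-d^{-2}$.
\end{theorem}

In particular, Mohsen's hypersurfaces are more hyperbolic than typical ones by a factor of order at least $(\log d)^{1/4}$.

\begin{corollary}\label{moments}
For $d\geq d_0$ and $1\leq p\leq cd^2$, the quantity $(\mathbf E\,\B(Y)^p)^{1/p}$ lies between two constant multiples of $(p+\log d)^{1/4}/\sqrt d$. It is infinite for $p\geq Cd^2$.
\end{corollary}

The upper bound in Theorem~\ref{main} needs two arguments. When $b$ is at most a power of $d$, we take a union bound over a finite net of discs (Section~\ref{S3}). This is close to the finite sampling of discs described in \cite{GHX}. It gives no improvement once $b$ exceeds a power of $d$.

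For larger $b$ we differentiate along the universal family. In Section~\ref{S4} we show that an approximate disc of characteristic $t$ resists deformation of the equation, by a factor $e^{cdt}$, in at least $cd$ directions. This is an analytic version of the deformation argument of Clemens, Ein and Voisin \cite{Cle,Ein,Voi}. It uses the vector fields with simple poles on the universal hypersurface, which are the order zero case of Siu's slanted fields \cite{Siu}. Subspaces of small codimension are handled by exterior powers, in the spirit of Green \cite{Gre}. In Section~\ref{S5} we deduce a bound on volume. The principle is Yomdin's quantitative Sard theorem \cite{Yom}, but we need explicit dependence on the dimension, which we get from Lelong's inequality.

The lower bounds (Section~\ref{S6}) come from making one monomial dominate near a piece of a line, as Sodin and Tsirelson \cite{ST} did for the hole probability of a Gaussian entire function.

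We do not determine the best constants $c$ and $C$, and we have not optimized $d_0$. The degree range of Kobayashi's conjecture is not improved here.

\section{Preliminaries}

The letters $c,C$ denote positive constants depending only on $n$, and $d$ is always large in terms of $n$. We write $D(z,r)$ for an open disc and $D_r=D(0,r)$. The events considered are projections of Borel sets, hence Lebesgue measurable.

\subsection{Kostlan forms}
Let $S_d$ be the space of forms of degree $d$ on $\C^{n+1}$. Its dimension is $N\leq(d+1)^n$. We declare the monomials $\sqrt{d!/\alpha!}\,x^\alpha$ orthonormal. This product is unitarily invariant. For a linear form $\ell$ and $Q\in S_{d-1}$ one has
\begin{gather*}
|F(x)|\leq\|F\||x|^d,\qquad \|\partial_jF\|\leq d\|F\|,\qquad \|\ell^d\|=|\ell|^d,\\
d^{-1/2}|\ell|\,\|Q\|\leq\|\ell Q\|\leq|\ell|\,\|Q\|.
\end{gather*}
In any unitary coordinates, the coefficients of a Kostlan form in this basis are independent, with density $\pi^{-1}e^{-|a|^2}$. Since $\mathbf E\,e^{\|F\|^2/2}=2^N$,
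\begin{equation}\label{norm}
\Prob(\|F\|>s)\leq2^Ne^{-s^2/2}.
\end{equation}
For $u\in\C^n$ write $\mathsf F(u)=F(1,u)$.

\begin{lemma}\label{sup}
For all $r,s>0$,
\[
\Prob\Big(\sup_{|u|\leq r}|\mathsf F|>s(1+4r^2)^{d/2}\Big)\leq2\cdot4^ne^{-s^2/2}.
\]
\end{lemma}

\begin{proof}
The function $\exp\big(\frac12|\mathsf F|^2(1+4r^2)^{-d}\big)$ has expectation at most $2$ at each point of the ball $|u|\leq2r$. It is subharmonic, so its supremum on $|u|\leq r$ is at most $4^n$ times its mean on that ball. Apply Markov's inequality.
\end{proof}

The next lemma gives the vector fields of \cite{Voi} with a bound on their norms.

\begin{lemma}\label{fields}
Let $H\in S_d$ vanish at $y^0\in\C^{n+1}\setminus\{0\}$. There is a linear map $M\colon\C^{n+1}\to S_d$ such that $M(y^0)=H$, the form $M(y)$ vanishes at $y$ for every $y$, and $\|M(y)\|\leq n\sqrt d\,\|H\|\,|y|/|y^0|$.
\end{lemma}

\begin{proof}
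We may assume $y^0=\e_0=(1,0,\dots,0)$. Distribute the monomials of $H$ to write $H=\sum_{j\geq1}x_jQ_j$ with $\|Q_j\|\leq\sqrt d\,\|H\|$. Take $M(y)=\sum_{j\geq1}(y_0x_j-y_jx_0)Q_j$.
\end{proof}

\subsection{Brody discs}
A \emph{Brody disc of radius $R$} is a map $f$ to $\PP^n$, holomorphic near $\overline D_R$, with $\|f'(0)\|=1$ and $\|f'\|\leq2$ on $\overline D_R$. We recall Brody's reparametrization.

\begin{lemma}\label{brody}
If $\B(Y)>b$, then $Y$ contains a Brody disc of radius $b/2$.
\end{lemma}

\begin{proof}
Take a map $\varphi$ to $Y$, holomorphic near $\overline D_1$, with $\|\varphi'(0)\|\geq b$. Let $z_0$ maximize $(1-|z|)\|\varphi'(z)\|$, and put $f(z)=\varphi(z_0+z/\|\varphi'(z_0)\|)$.
\end{proof}

A lift $\f$ of $f$ to $\C^{n+1}\setminus\{0\}$ satisfies $\Delta\log|\f|=2\|f'\|^2$. For a disc $D\subset D_R$ with Green function $g_D\geq0$, put
\[
U_D(z)=\frac1\pi\int_Dg_D(z,\zeta)\|f'(\zeta)\|^2\,dA(\zeta),\qquad T(z,r)=U_{D(z,r)}(z).
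\]
The function $U_D$ increases with $D$, and $f$ has a lift on $D$ with $\log|\f|=-U_D$. For a Brody disc,
\begin{equation}\label{T}
0\leq U_{D(z,r)}\leq2r^2,\qquad T(0,r)\geq\tfrac1{64}\log r\quad(1\leq r\leq R).
\end{equation}
To see the last inequality, write $f=[1:u]$ in unitary coordinates with $u(0)=0$. On $D_{1/4}$ we have $|u|\leq\tan\frac12<1$, so $\|f'\|\geq|u'|/2$. As $|u'(0)|=1$, the integral of $\|f'\|^2$ over $D_{1/4}$ is at least $\pi/64$.

\begin{lemma}\label{net}
Let $\sigma=\log(R/r)\geq1$ and $\Lambda\geq\sigma$. The holomorphic functions bounded by $1$ on $D_R$ can be split into at most $\exp(C\Lambda^2/\sigma)$ classes, so that two functions in the same class differ by at most $e^{-\Lambda}$ on $D_r$.
\end{lemma}

\begin{proof}
Expand in powers of $z/R$. All coefficients have modulus at most $1$. It suffices to specify the first $\lceil\Lambda/\sigma\rceil+3$ of them up to cells of diameter $e^{-\Lambda}/4$.
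\end{proof}

\subsection{Two classical results}
We use the corona theorem with bounds \cite{Ros}. If $\f$ is a holomorphic vector function on a disc and $\delta\leq|\f|\leq1$, there is a holomorphic $\g$ with $\g\cdot\f=\sum\g_j\f_j=1$ and $|\g|\leq C\delta^{-4}$.

We also use the volume estimates for analytic sets in a Hermitian space \cite{Chi}. A closed analytic set of pure dimension $\nu$ has volume at least $\pi^\nu/\nu!$ in the unit ball around any of its points (Lelong). An algebraic set of pure dimension $\nu$ and degree $\mathsf D$ has volume at most $\mathsf D\,\pi^\nu r^{2\nu}/\nu!$ in any ball of radius $r$.

\section{Discs of moderate size}\label{S3}

\begin{proposition}\label{moderate}
The upper bound of Theorem~\ref{main} holds for $C\beta_d\leq b\leq d^{1/4}$.
\end{proposition}

\begin{proof}
Put $R=b/2$. By monotonicity in $b$, it suffices to treat the cases
\[
\text{(a) }\ R\leq1/8,\qquad\qquad\text{(b) }\ 1\leq R\leq d^{1/4}.
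\]
Let $K\geq8$ be a constant to be chosen in terms of $n$. Put $r=R/K$ in case (a) and $r=1/K$ in case (b). Set
\[
m=\lfloor dr^2\rfloor,\qquad\sigma=\log(R/r)\geq\log K .
\]
Note that $m\to\infty$ with $d$, and that $\sigma\leq m$ for large $d$.

We must bound the probability that $Y$ contains a Brody disc $f$ of radius $R$. Cover $\PP^n$ by $Cr^{-2n}\leq Cd^n$ balls of radius $r$. By unitary invariance, at the cost of this factor we may suppose that $f(0)$ is within distance $r$ of $[\e_0]$. Then $f=[1:u]$ with $|u|\leq4r$ on $D_r$. In case (a) we also have $|u|\leq4R$ on $D_R$.

By Lemma~\ref{sup} and \eqref{norm}, both with $s=e^m$, the following bounds hold outside an event of probability $C\exp(-e^m)$:
\begin{equation}\label{good}
\begin{aligned}
&|\mathsf F|\leq e^{101m}\ \text{ on }|u|\leq5r,\\
&|\mathsf F|\leq e^{65K^2m}\ \text{ on }|u|\leq4R&&\text{in case (a)},\\
&\|F\|\leq e^m&&\text{in case (b)}.
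\end{aligned}
\end{equation}
The first gives $|\nabla\mathsf F|\leq e^{101m}/r$ on $|u|\leq4r$. Let $\mathcal A$ be the deterministic set of pairs $(u,\phi)$ on $D_r$, with $\phi=\mathsf F\circ u$, that arise from some $F$ satisfying \eqref{good} and some such disc.

We describe each pair by at most $n+2$ holomorphic functions bounded by $1$ on $D_R$. The roots below exist because the pull-back of $F$ either has no zero or vanishes identically.

In case (a) we use the components of $u/4R$ and the function $e^{-65K^2}w$, where $w^m=\phi$. On $D_r$ we have $|w|\leq e^{101}$.

In case (b) we use a lift $\f$ with $e^{-2R^2}\leq|\f|\leq1$, and a function $w$ with $w^d=e^{-m}F(\f)$. On $D_r$ we have
\[
|\f_0|\geq\tfrac12e^{-2R^2},\qquad u_j=\f_j/\f_0,\qquad\phi=e^m(w/\f_0)^d,\qquad|w/\f_0|^d\leq e^{100m}.
\]
Here $R^2+\log d=o(m)$.

Let $\Lambda\geq\sigma$, and apply Lemma~\ref{net} with precision $e^{-2\Lambda}$ to these functions. This splits $\mathcal A$ into at most $\exp(C_0\Lambda^2/\sigma)$ classes, where $C_0$ does not depend on $K$. In both cases, for $d$ large, two pairs in the same class satisfy
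\[
|u-\tilde u|/r+|\phi-\tilde\phi|\leq e^{102m-2\Lambda}\quad\text{on }D_r .
\]
Take $\Lambda=m\sigma/C_0$, and choose $K$ with $\log K\geq300C_0$. Then $\Lambda\geq300m$, and there are at most $e^{m\Lambda}$ classes. Fix a representative $(\tilde u,\tilde\phi)$ of each. If $F$ satisfies \eqref{good} and produces a pair in that class, then
\begin{equation}\label{small}
|\mathsf F\circ\tilde u-\tilde\phi|\leq e^{-\Lambda}\quad\text{on }D_r .
\end{equation}

It remains to bound the probability of \eqref{small}. Put $\mu=|(1,\tilde u(0))|\geq1$. In suitable unitary coordinates, the first two components of $(1,\tilde u)$ are $\mu+O(z)$ and $\mu z+O(z^2)$. Let $a_j$ be the coefficient in $F$ of $\binom dj^{1/2}x_0^{d-j}x_1^j$. This monomial pulls back to $\binom dj^{1/2}\mu^dz^j+O(z^{j+1})$.

Condition on all coefficients other than $a_1,\dots,a_m$. For $j=1,\dots,m$ in turn, Cauchy's inequality and \eqref{small} confine $a_j$ to a disc whose centre depends on $a_1,\dots,a_{j-1}$. Its radius is at most
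\[
e^{-\Lambda}r^{-j}\tbinom dj^{-1/2}\leq e^{-\Lambda}(j/dr^2)^{j/2}\leq e^{-\Lambda}.
\]
So \eqref{small} has probability at most $e^{-2m\Lambda}$. Altogether,
\[
\Prob(\B(Y)>b)\leq Cd^n\big(e^{-m^2\sigma/C_0}+\exp(-e^m)\big)\leq Cd^ne^{-cm^2\sigma}.
\]
In both cases $m^2\sigma\geq cd^2\log(1+b^4)$. The factor $Cd^n$ is absorbed once $b/\beta_d$ exceeds a large constant.
\end{proof}

\section{Obstructions to deforming a large disc}\label{S4}

Fix an integer $A\geq1$, which will depend only on $n$. Let $t\geq n\log(d+1)$, so that $d^2\leq e^t$ and $N\leq e^t$. Put
\[
\rho=e^{-10Adt}.
\]
For $h=\sum c_jz^j$, scalar or vector valued, let $\|h\|_2^2=\sum4^j|c_j|^2$. This is the norm of the Hardy space $H^2$ of $D_2$, and
\[
\tfrac12\sup_{\overline D_1}|h|\leq\|h\|_2\leq\sup_{D_2}|h| .
\]

Let $\|F\|\leq e^t$. An \emph{approximate disc} for $F$ consists of polynomials $\f,\g\in\C[z]^{n+1}$ and $w,h,\Pi\in\C[z]$, with $\Pi$ monic, and of a linear form $\ell$, such that
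\begin{gather}
|\f|,|\g|,|w|\leq e^{At},\qquad|\g\cdot\f-1|\leq\tfrac12\qquad\text{on }\overline D_1,\label{A1}\\
|F(\f)-w^d|\leq\rho,\qquad|\ell(\f)-\Pi h|\leq\rho\qquad\text{on }\overline D_1,\label{A2}\\
|\f(0)-\e_0|\leq\tfrac4d,\quad|\ell-x_0|\leq\tfrac4d,\quad|w(0)|\geq e^{-22At},\quad|\Pi(0)|\leq e^{-t/2}.\label{A3}
\end{gather}
The function $w$ lets us treat $X$ and its complement together. The polynomial $\Pi$ records that the disc meets the hyperplane $\ell=0$ with counting function of order at least $t$.

For $\xi=(\xi',\xi'')\in(H^2)^{n+1}\times H^2$, let
\[
\mathcal L\xi=\nabla F(\f)\cdot\xi'-d\,w^{d-1}\xi''
\]
be the linearization of $F(\f)-w^d$. We measure the cost of following a variation $G\in S_d$ of the equation by
\[
q(G)^2=\min_\xi\Big(e^{-2At}\|\xi\|_2^2+\rho^{-2}\|\mathcal L\xi+G(\f)\|_2^2\Big).
\]
This is a least squares problem. Hence the minimizer $\xi_G$ is linear in $G$, and $q^2$ is a Hermitian form. Put
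\[
\theta=\min\Big(\frac1{200A},\frac1{16(n+2)}\Big),\qquad m=\lfloor\theta d\rfloor .
\]

\begin{proposition}\label{obstruction}
Let $d$ be large in terms of $n$ and $A$. For every approximate disc there is a set $I$ of $m$ monomials such that $q(G)\geq e^{\theta dt}\|G\|$ for all $G$ in their span $W_I$.
\end{proposition}

\begin{proof}
Put $\lambda=\exp\big(\frac{dt}{8(n+2)}\big)$. We claim that $q^2$ has at least $m$ eigenvalues $\geq\lambda^2$.

Granting this, let $E$ be spanned by $m$ corresponding orthonormal eigenvectors. By the Cauchy--Binet formula, for some $I$ the orthogonal projection $W_I\to E$ has determinant of modulus at least $N^{-m/2}$. Its singular values are at most $1$, so each is at least $N^{-m/2}$. Hence $q(G)\geq\lambda e^{-mt/2}\|G\|\geq e^{\theta dt}\|G\|$ on $W_I$.

Suppose the claim is false. We will construct a determinant which is not small at $0$, has moderate size, and is nearly divisible by $\Pi^d$.

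\emph{Step 1: solving the linearized equation.}
Let $E$ now be the span of all eigenvectors with eigenvalue $\geq\lambda^2$, so that $\dim E<m$. Write $G=G'+G''$ with $G'\perp E$ and $G''\in E$. Then $q(G')\leq\lambda\|G\|$. The space $\mathcal V=\C^{n+2}\oplus E$ has dimension $p\leq2\theta d$. For $z\in\overline D_1$ define linear maps $\Psi_z\colon S_d\to\mathcal V$ and $\chi_z\colon\mathcal V\to\C$ by
\[
\Psi_z(G)=\big(\xi_{G'}(z),G''\big),\qquad\chi_z(\xi,H)=H(\f(z))-\mathcal L_z\xi ,
\]
where $\mathcal L_z$ is $\mathcal L$ with its coefficients evaluated at $z$. Both are holomorphic in $z$. By the definition of $q$,
\begin{equation}\label{psi}
|\xi_{G'}(z)|\leq2\lambda e^{At}\|G\|,\qquad|\chi_z\Psi_z(G)-G(\f(z))|\leq2\lambda\rho\|G\|.
\end{equation}

\emph{Step 2: a frame at the origin.}
Consider the following $p$ pairs $(v_j,H_j)$, each made of a $\mathcal V$-valued function and a form:
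\begin{itemize}
\item $v=\big((-\f_0\e_i,0),0\big)$ and $H=x_0\partial_iF$, for $0\leq i\leq n$;
\item $v=\big((0,w),0\big)$ and $H=d\cdot F$;
\item $v=(0,H)$, for $H$ in an orthonormal basis of $E$.
\end{itemize}
They satisfy $\|H_j\|\leq e^{2t}$ and $|\chi v_j-H_j(\f)|\leq d\rho$. Moreover,
\begin{equation}\label{frame}
\big|\det(v_1(0),\dots,v_p(0))\big|=|\f_0(0)|^{n+1}|w(0)|\geq\tfrac12e^{-22At}.
\end{equation}

Put $\alpha_j=H_j(\f(0))/\ell(\f(0))^d$. By \eqref{A3}, $|\alpha_j|\leq Ce^{2t}$ and $\|\ell^d\|\leq C$. Apply Lemma~\ref{fields} to $H_j-\alpha_j\ell^d$ at the point $\f(0)$. This gives linear maps $M_j$ with $\|M_j(y)\|\leq e^{3t}|y|$. Define
\begin{gather*}
s_j(z)=v_j(z)+\Psi_z\big(M_j(\f(z))-H_j\big)\qquad(1\leq j\leq p),\\
s_0(z)=\Psi_z(\ell^d),\qquad s_*(z)=\Psi_z\big((\g(z)\cdot x)^d\big).
\end{gather*}
The form $M_j(\f(z))$ vanishes at $\f(z)$. So \eqref{psi} and \eqref{A2} give, on $\overline D_1$,
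\begin{equation}\label{chi}
|\chi s_j|\ \ (j\geq1),\quad|\chi s_0-(\Pi h)^d|,\quad|\chi s_*-(\g\cdot\f)^d|\ \ \leq\ \rho e^{2Adt}.
\end{equation}

\emph{Step 3: the determinant.}
We have $v_j(0)=s_j(0)+\alpha_js_0(0)$. Expand \eqref{frame} by multilinearity. It follows that some $p\times p$ minor $\Delta$ of the matrix $(s_0,s_1,\dots,s_p)$ satisfies
\begin{equation}\label{low}
|\Delta(0)|\geq e^{-26At}\geq e^{-dt/10}.
\end{equation}
By \eqref{psi}, the entries of this matrix are at most $\lambda e^{6At}$ in the first $n+2$ rows, and at most $e^{6At}$ in the others. Since $p!\leq e^{pt}$,
\begin{equation}\label{up}
|\Delta|\leq\lambda^{n+2}e^{7Apt}\leq e^{dt/5}\quad\text{on }\overline D_1 .
\end{equation}
For each column $s_j$ of $\Delta$, let $\Delta_j$ be the determinant obtained by replacing that column with $s_*$. The same estimate gives $|\Delta_j|\leq e^{2Adt}$.

\emph{Step 4: divisibility.}
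Cramer's rule reads $\Delta s_*=\sum_j\Delta_js_j$. Apply $\chi$, use \eqref{chi}, and divide by $(\g\cdot\f)^d$, whose modulus is at least $2^{-d}$. We obtain
\[
|\Delta-\Pi^d\psi|\leq2^d(p+1)\rho e^{4Adt}\leq e^{-dt}\quad\text{on }\overline D_1 .
\]
Here $\psi=\Delta_0h^d/(\g\cdot\f)^d$ if $s_0$ is a column of $\Delta$, and $\psi=0$ otherwise. In either case $\psi$ is holomorphic near $\overline D_1$.

Since $\Pi$ is monic, the mean of $\log|\Pi|$ on the unit circle is nonnegative. Therefore $\log|\psi(0)|$ is at most the mean of $\log|\Pi^d\psi|$, and \eqref{up} gives $|\psi(0)|\leq2e^{dt/5}$. By \eqref{A3},
\[
|\Delta(0)|\leq2e^{-dt/2+dt/5}+e^{-dt}.
\]
This contradicts \eqref{low}.
\end{proof}

\section{Volume of the set of equations admitting a large disc}\label{S5}

\subsection{A polynomial encoding}
We express all the conditions \eqref{A1}--\eqref{A3} as the boundedness of one polynomial map. For integers $t\geq n\log(d+1)$ and $0\leq k\leq At$, let $\mathcal U_{t,k}$ be the affine space of tuples
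\[
\mathbf u=(\f,\g,w,h,\Pi,\ell,\tau).
\]
Here $\f,\g,w,h$ have degree at most $10Adt$, the polynomial $\Pi$ is monic of degree $k$, and $\tau\in\C$. The dimension of $\mathcal U_{t,k}$ is $\nu\leq CAdt$. Let $\Phi(\mathbf u,F)$ have the components
\begin{gather*}
4e^{-At}(\f,\g,w,h,\Pi),\qquad\tfrac d2(\ell-x_0),\qquad e^{-21At}\tau,\\
\tfrac d2(\f(0)-\e_0),\qquad e^{2t/3}\Pi(0),\qquad4(\tau w(0)-1),\qquad8(\g\cdot\f-1),\\
4\rho^{-1}\big(F(\f)-w^d\big),\qquad4\rho^{-1}\big(\ell(\f)-\Pi h\big).
\end{gather*}
It takes values in a finite dimensional orthogonal sum, with the norm $\|\cdot\|_2$ on polynomials.

The map $\Phi$ has degree at most $d+1$ in $(\mathbf u,F)$. The components on the first line show that each $\Phi(\cdot,F)$ is a closed embedding. If $\|F\|\leq e^t$ and $\|\Phi(\mathbf u,F)\|<2$, then \eqref{A1}--\eqref{A3} hold, so $\mathbf u$ gives an approximate disc for $F$. Put
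\[
\mathcal E_{t,k}=\big\{F:\ \|F\|\leq e^t\text{ and }\|\Phi(\mathbf u,F)\|\leq1\text{ for some }\mathbf u\in\mathcal U_{t,k}\big\}.
\]

Fix a set $\mathcal R$ of at most $(3d)^{2n+2}$ unitary maps such that every unit vector is within $1/d$ of some $U\e_0$ with $U\in\mathcal R$.

\begin{lemma}\label{approx}
One can choose $A=A(n)$ so that the following holds. If $b\geq d^{1000n}$, $\|F\|\leq b^{1/130}$ and $\B(Y)>b$, then $F\circ U\in\mathcal E_{t,k}$ for some $U\in\mathcal R$, some $t\geq\frac1{130}\log b$ and some $k\leq At$.
\end{lemma}

\begin{proof}
\emph{Choice of a subdisc.}
Let $f$ be a Brody disc of radius $R=b/2$ in $Y$. For $1\leq r\leq R/2$ put
\[
\Theta(r)=\max_{|z|\leq r}T(z,r).
\]
By \eqref{T}, $\frac1{64}\log r\leq\Theta(r)\leq2r^2$. Let $A_0=16^5$. Some $r=16^j\sqrt R$, with $j\geq0$ and $16r\leq R/2$, satisfies $\Theta(16r)\leq A_0\Theta(r)$. Otherwise $\Theta$ would reach the value $(\sqrt R/32)^5>R^2$.

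Choose $|z_0|\leq r$ with $T(z_0,r)=\Theta(r)$, call this number $T$, and put $t=\lfloor T\rfloor$. Then
\[
t\geq\tfrac1{130}\log b\geq7n\log d,\qquad\|F\|\leq e^t .
\]
For $z\in D=D(z_0,8r)$ we have $U_D(z)\leq T(z,16r)\leq A_0T$. Hence $z\mapsto f(z_0+rz)$ has a lift $\f$ on $D_8$ with
\[
|\f(0)|=1,\qquad e^{-A_0T}\leq|\f|\leq e^{A_0T}.
\]
By Jensen's formula, the mean of $\log|\f|$ on the unit circle is $T$. Replacing $(F,\f)$ by $(F\circ U,U^{-1}\f)$, we may assume $|\f(0)-\e_0|\leq1/d$.

\emph{Choice of $\g$, $\ell$, $\Pi$, $h$.}
By the corona theorem there are a holomorphic $\g$ and an integer $A_1=A_1(n)$ with $\g\cdot\f=1$ and $|\f|,|\g|\leq e^{A_1t}$ on $D_8$. We take $A=3A_1$.

Let $a$ be uniformly distributed among unit linear forms. Averaging first over its phase gives
\[
\mathbf E\log|x_0+a(x)/d|\ \geq\ \mathbf E\log|a(x)/d|\ =\ \log|x|-\log d-C .
\]
So for some $\ell=x_0+a/d$, the mean of $\log|\ell(\f)|$ on the unit circle is at least $T-\log d-C$. Also $\frac12\leq|\ell(\f(0))|\leq2$.

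Write $\ell(\f)=\Pi h$, where $\Pi$ is the monic polynomial whose roots are the zeros of $\ell(\f)$ in $D_1$. Jensen's formula on the circles of radii $1$ and $4$ gives
\[
|\Pi(0)|\leq e^{-3t/4},\qquad k=\deg\Pi\leq A_1t .
\]
Thus $|\Pi|\leq3^k\leq e^{2A_1t}$ on $D_2$. As $|\Pi|\geq1$ outside $D_2$, the maximum principle gives $|h|\leq2e^{A_1t}$ on $D_8$.

\emph{Choice of $w$ and $\tau$.}
The function $F(\f)$ has no zero or vanishes identically. It therefore has a holomorphic $d$-th root $w_0$, and $|w_0|\leq e^{2A_1t}$.

If $|w_0|\geq e^{-11At}$ at some point of $D_2$, take $w=w_0$. Harnack's inequality for $2A_1t-\log|w_0|$ then gives $|w(0)|\geq e^{-20At}$. Otherwise take for $w$ the constant $e^{-11At}$. In both cases $|F(\f)-w^d|\leq2e^{-11Adt}$ on $D_2$. Put $\tau=1/w(0)$.

\emph{Truncation.}
Replace $\f,\g,w,h$ by their Taylor polynomials of degree $10Adt$. On $D_2$ this changes them by at most $e^{At}4^{-10Adt}$. Afterwards the three functions
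\[
\g\cdot\f-1,\qquad F(\f)-w^d,\qquad\ell(\f)-\Pi h
\]
have modulus at most $5e^{-11Adt}$ on $D_2$. The two components of $\Phi$ carrying the factor $d/2$ have norm at most $1/2$. All the others tend to $0$ as $d\to\infty$, uniformly in the data. Hence $\|\Phi\|\leq1$.
\end{proof}

\subsection{The volume estimate}

\begin{proposition}\label{volume}
For $d$ large and all $t,k$ as above, $\Prob(\mathcal E_{t,k})\leq e^{-\theta^2d^2t}$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of pairs $(\mathbf u,F)$ with $\|F\|\leq e^t$ and $\|\Phi(\mathbf u,F)\|<2$. For a Borel set $\Omega'\subset\Omega$, let $V_F(\Omega')$ be the $2\nu$-dimensional volume of $\{\Phi(\mathbf u,F):(\mathbf u,F)\in\Omega'\}$. By Lelong's inequality,
\begin{equation}\label{lelong}
V_F(\Omega)\geq\pi^\nu/\nu!\qquad\text{for }F\in\mathcal E_{t,k}.
\end{equation}

Put $\delta=e^{-\theta dt}$. At a point of $\Omega$, the differential $\Phi'$ satisfies $\|\Phi'(\dot{\mathbf u},G)\|\geq q(G)$, as one sees by taking $\xi=(\dot\f,\dot w)$. For a set $I$ of $m$ monomials, let $\Omega_I\subset\Omega$ be the relatively closed set on which
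\[
\|G\|\leq\delta\,\|\Phi'(\dot{\mathbf u},G)\|\qquad\text{for all }\dot{\mathbf u}\text{ and all }G\in W_I .
\]
By Proposition~\ref{obstruction}, these sets cover $\Omega$. There are at most $N^m$ of them.

Fix $I$ and $F_0\in W_I^\perp$. Let $Z$ be the image of $\mathcal U_{t,k}\times W_I$ under the closed embedding
\[
(\mathbf u,G)\longmapsto\big(\Phi(\mathbf u,F_0+G),\,e^{-t}G\big).
\]
It is a smooth algebraic variety of dimension $\nu+m$. By B\'ezout's theorem its degree is at most $(d+1)^{\nu+m}$. The part of $Z$ coming from $\Omega_I$ lies in the ball of radius $3$. On that part, the map $G\colon Z\to W_I$ has differential of norm at most $\delta$, hence normal Jacobian at most $\delta^{2m}$. The coarea formula gives
\[
\int_{W_I}V_{F_0+G}(\Omega_I)\,dG\ \leq\ \delta^{2m}(9d+9)^{\nu+m}\frac{\pi^{\nu+m}}{(\nu+m)!}.
\]
The Gaussian density on $W_I$ is at most $\pi^{-m}$. Integrate over $F_0$, sum over $I$, and compare with \eqref{lelong}:
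\[
\Prob(\mathcal E_{t,k})\leq N^m\delta^{2m}(9d+9)^{\nu+m}\leq\exp\big(-2m\theta dt+Cdt\log d\big).
\]
Since $m=\lfloor\theta d\rfloor$, this proves the assertion for $d$ large, independently of $t$ and $k$.
\end{proof}

\subsection{The upper bound in Theorem~\ref{main}}
For $b\geq d^{1000n}$, Lemma~\ref{approx}, Proposition~\ref{volume} and \eqref{norm} give
\[
\Prob(\B(Y)>b)\leq2^Ne^{-b^{1/65}/2}+(3d)^{2n+2}\!\!\sum_{t\geq(\log b)/130}\!\!(At+1)e^{-\theta^2d^2t}\ \leq\ b^{-cd^2}.
\]
For $d^{1/4}\leq b\leq d^{1000n}$, use monotonicity and Proposition~\ref{moderate} at $d^{1/4}$. This only changes $c$, because $\log b$ is comparable to $\log d$. Smaller values of $b$ are covered by Proposition~\ref{moderate} itself.\qed

\section{Construction of discs and end of the proofs}\label{S6}

Let $a_{jl}$ be the Gaussian coefficient in $F$ of the normalized monomial $x_0^{d-j-l}x_1^jx_2^l$. Then
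\[
F(1,z,y/\sqrt d,0,\dots,0)=\sum_{j+l\leq d}a_{jl}\gamma_{jl}z^jy^l,\qquad\gamma_{01}=1,\quad\gamma_{jl}^2\leq\tbinom dj\big/l! .
\]
Given $b>0$, put $L=d\log(1+64b^2)$. Since $\binom dj(8b)^{2j}\leq e^L$,
\begin{equation}\label{gamma}
\gamma_{jl}(2b)^j\leq e^{L/2}4^{-j}\big/\sqrt{l!}.
\end{equation}

\begin{lemma}\label{construct}
Suppose that $L$ exceeds a suitable absolute constant, and that
\begin{enumerate}
\item[(i)] $|a_{01}|\geq1$;
\item[(ii)] $|a_{jl}|\leq2^je^{-3L}$ for $l\leq1$ and $(j,l)\neq(0,1)$;
\item[(iii)] $|a_{jl}|\leq2^{j+l}e^L$ for $l\geq2$.
\end{enumerate}
Then $\B(X)>b$ and $\B(\PP^n\setminus X)>b$.
\end{lemma}

\begin{proof}
Put $\eta=e^{-2L}$, and let $|z|\leq2b$ and $|y|=\eta$. By \eqref{gamma}, the terms other than $a_{01}y$ have total modulus at most
\[
4e^{-5L/2}+C\eta^2e^{3L/2}<\eta\leq|a_{01}y| .
\]
So the graph of the constant $y=\eta$ over $D_{2b}$ avoids $X$. By Rouch\'e's theorem there is exactly one root $y(z)$ in $|y|<\eta$. It is simple, hence holomorphic in $z$, and its graph lies in $X$.

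For a map $[1:u]$, the Fubini--Study derivative is at least $|u'|/(1+|u|^2)$. Both graphs therefore have derivative greater than $1/2$ at $z=0$. Rescale $D_{2b}$ to the unit disc.
\end{proof}

\subsection{The lower bound in Theorem~\ref{main}}
For $b\geq\beta_d$, the number $L$ tends to infinity with $d$. Recall that
\[
\Prob(|a_{jl}|\leq s)=1-e^{-s^2}\geq\tfrac12\min(1,s^2).
\]
Condition (i) has probability $1/e$. For $j>6L$ we have $2^je^{-3L}\geq(2/\sqrt e)^j$. So these cases of (ii), together with (iii), hold with probability at least $1/2$. There remain at most $2\min(d,6L)+2$ conditions, each of probability at least $e^{-6L}/2$. By independence,
\[
\Prob(\B(Y)>b)\geq\exp\big(-CL\min(d,L)\big).
\]
For $b\leq1$ we have $L^2\leq Cd^2\log(1+b^4)$, and for $b\geq1$ we have $dL\leq Cd^2\log(1+b^4)$. This completes the proof of Theorem~\ref{main}.\qed

\subsection{Proof of Theorem~\ref{typical}}
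Theorem~\ref{main} gives $\Prob(\B(Y)>C\beta_d)\leq d^{-3}$ for $C$ large.

For the other inequality, take $b=c_0\beta_d$ with $c_0$ small. Then $L\sim64c_0^2\sqrt{\log d}$, so $e^L\geq\log d$ for $d$ large. We try Lemma~\ref{construct} in $J=\lfloor d^{1/4}\rfloor$ coordinate systems, obtained by rotating $(x_0,x_1)$ through the angles $1/J,2/J,\dots,1$.

Outside an event of probability $JNe^{-(\log d)^2}$, all coefficients in all these systems have modulus at most $\log d$. Then (iii) holds in every system, and so does (ii) for $j>6L$. The remaining conditions involve only the $a_{jl}$ with $j\leq6L$ and $l\leq1$. In any one system they hold with probability at least $e^{-CL^2}\geq d^{-1/8}$, if $c_0$ is small enough.

We check that these events are almost independent. The Hermitian product of two products of $d$ linear forms is the permanent of the matrix of their pairwise products, divided by $d!$. Take two of our monomials from different systems. Each term of the permanent then has at least $d-12L-2$ factors of modulus at most $\cos(1/J)$, and its other factors have modulus at most $1$. After normalization, the covariance of the two coefficients is at most
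\[
d^{6L+1}\big(\cos(1/J)\big)^{d-12L-2}\leq e^{-\sqrt d/3}
\]
in modulus.

There are fewer than $d$ coefficients involved. Let $\Sigma$ be their covariance matrix. The relative entropy of their law with respect to the standard one is
\[
\operatorname{tr}(\Sigma-\mathrm{Id})-\log\det\Sigma\leq\|\Sigma-\mathrm{Id}\|_{\rm HS}^2 .
\]
By Pinsker's inequality, the two laws are within $e^{-\sqrt d/4}$ in total variation. Therefore
\[
\Prob\big(\B(Y)\leq c_0\beta_d\big)\leq JNe^{-(\log d)^2}+(1-d^{-1/8})^J+e^{-\sqrt d/4}\leq d^{-3}.
\]
This proves the theorem.\qed

\subsection{Proof of Corollary~\ref{moments}}
Let $a=cd^2$ be the exponent in the upper bound of Theorem~\ref{main}, and let $1\leq p\leq a$. Put $b_1=\max\big(C\beta_d,(p/a)^{1/4}\big)$. Bernoulli's inequality gives $(1+b^4)^a\geq(ab^4/p)^p$. Hence $\Prob(\B(Y)>b)\leq(b_1/b)^{4p}$ for $b\geq b_1$, and integration yields $\mathbf E\,\B(Y)^p\leq\frac43b_1^p$.

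For the reverse inequality, suppose first that $p\geq C^4\log d$. Theorem~\ref{main} then shows that $\B(Y)>p^{1/4}/\sqrt d$ with probability at least $e^{-Cp}$. For smaller $p$, use Theorem~\ref{typical}. Finally, the lower bound of Theorem~\ref{main} makes the moment infinite for $p\geq4Cd^2$.\qed

\end{document}
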